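\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\partial}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rss}{\operatorname{ss}}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On mutation equivalence of Lagrangian fillings}
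\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D12. Secondary: 57K33, 13F60.}

\begin{abstract}
We prove that any two graded exact Lagrangian fillings of a Legendrian positive braid closure are related by Hamiltonian isotopies and Lagrangian disk surgeries. It follows that the toric chart of every such filling is a cluster torus. We also prove that every such filling is Hamiltonian isotopic to the projection of a Legendrian weave. The proofs use almost complex structures all of whose curves are Lagrangian. Compactness comes from a new area bound, obtained with the microlocal theory of sheaves.
\end{abstract}

\maketitle

\section{Introduction}

This article studies arbitrary exact Lagrangian fillings of positive braid closures, with no hypothesis on how they were constructed. We show that all graded fillings are obtained from a single one by Lagrangian disk surgeries. In particular, the cluster algebra of the braid accounts for the toric chart of each of them.

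\subsection{Scientific context}
Many Lagrangian fillings have been constructed, by pinching sequences \cite{EHK}, Legendrian loops \cite{CG1} and weaves \cite{CZ}. They are distinguished by the algebraic tori they define in a moduli space of augmentations or sheaves \cite{STWZ,CW}, or by invariants of these tori such as the Newton polytopes of Capovilla-Searle and Casals \cite{CC}.

Casals conjectured that the fillings of a positive braid closure are classified by the seeds of a cluster algebra; see \cite[Section 5]{C1} and \cite[Section 1]{CG2}. There are three assertions in this classification: every seed comes from a filling, every filling gives a seed, and the seed determines the filling. Casals and Gao \cite{CG2} proved the first for rainbow closures, by iterating disk surgeries. The other two require control of an unknown Lagrangian surface. This was achieved for the unknot by Eliashberg and Polterovich \cite{EP} and for the Hopf link by Thomson \cite{Th}. For general braids, it is known that the fillings given by Demazure weaves are connected by mutations and give cluster seeds \cite{CGGLSS,C2}.

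We prove the second assertion for graded fillings of all positive braids, as a consequence of a stronger geometric statement. We do not prove the third.

\subsection{Main results}
Let $\beta$ be a positive braid word on $n$ strands whose Demazure product is the longest permutation, and let $\Delta_n$ be the half twist. We write $\La_\beta\subset(S^3,\xi_{st})$ for the $(-1)$-closure of $\beta\Delta_n$. The rainbow closure of any positive braid is of this form. Fillings are embedded and exact. A filling is \emph{graded} if the standard Maslov potential of the braid extends over it. For a rainbow closure which is a knot, every orientable filling is graded; see Subsection \ref{ssec:orientable}.

\begin{thm}\label{thm:main}
Any two graded fillings of $\La_\beta$ are related by a finite sequence of compactly supported Hamiltonian isotopies and Lagrangian disk surgeries. In particular, they are smoothly isotopic relative to $\La_\beta$.
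\end{thm}

A graded filling $L$ defines an open algebraic torus $T_L$ in the braid variety $X(\beta)$, and $\C[X(\beta)]$ is a cluster algebra \cite{CGGLSS}.

\begin{thm}\label{thm:cluster}
For every graded filling $L$ of $\La_\beta$, the chart $T_L\subset X(\beta)$ is a cluster torus.
\end{thm}

For rainbow closures, Theorem \ref{thm:cluster} and \cite{CG2} show that the charts of graded fillings are exactly the cluster tori. The first step towards Theorem \ref{thm:main} is a normal form.

\begin{thm}\label{thm:weave}
Every graded filling of $\La_\beta$ in $T^*\R^2$ is Hamiltonian isotopic to a simple branched cover of the base $\R^2$, and hence to the Lagrangian projection of a Legendrian weave.
\end{thm}

To prove this, we make the filling holomorphic for an almost complex structure whose complex lines are all Lagrangian, and we deform the cotangent fibers to a foliation by holomorphic planes. No symplectic form is known in advance to tame this structure. The following estimate takes the place of a taming form. The Lagrangian angle $\theta_\Pi$ is recalled in Subsection \ref{ssec:fillings}, and is normalized to vanish at infinity.

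\begin{thm}\label{thm:area}
Let $\B\subset\R^4$ be an open ball and $\theta:\R^4\to\R$ a continuous function. Consider the images $\Pi$ of the zero section under Hamiltonian isotopies compactly supported in $\B$ which satisfy $|\theta_\Pi-\theta|\le\pi/4$ along $\Pi$. The areas of the surfaces $\Pi\cap\B$ are bounded by a constant depending only on $\B$ and $\theta$.
\end{thm}

Once two fillings are branched covers, each solves an equation $\Delta u=F(q,du)$ for an $n$-valued function $u$. We interpolate between the two equations and show that the solution is unique and degenerates only by disk surgeries.

Several ideas come from earlier work. The description of special Lagrangian surfaces as holomorphic curves goes back to \cite{HL}, and the foliation argument to \cite{Gr,EP}. The use of torsion of sheaves is due to Tamarkin \cite{Ta}, and counts of long bars were related to geometric size in \cite{CGG,BP}. Our uniqueness lemma is modeled on Thomas--Yau uniqueness \cite{TY} and on harmonic maps to buildings \cite{KNPS}. Symmetric functions of pseudoholomorphic multisections are used in \cite{ST}, and neck pinches are central to Joyce's program \cite{Jo}.

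\section{Preliminaries on fillings and sheaves}

\subsection{Legendrian links and Lagrangian fillings}\label{ssec:fillings}
Let $\pi:\R^4=T^*\R^2\to\R^2$ be the projection $(q,p)\mapsto q$. We use the complex coordinates $z=q_1+iq_2=e^{s+i\vartheta}$ and $w=p_1-ip_2$, so that $p\,dq=\Re(w\,dz)$. Set
$$\Omega=d(q_1+ip_1)\wedge d(q_2+ip_2).$$
A \emph{grading} of an oriented Lagrangian $L$ is a continuous function $\theta_L$ with $\Omega|_L=e^{i\theta_L}d\mathrm{Area}$. The graph of $du$ has the standard grading $\theta(u)=\arctan\mu_1+\arctan\mu_2$, where $\mu_1,\mu_2$ are the eigenvalues of the Hessian. Note that $\theta(u)$ has the sign of $\Delta u$.

A front of $\beta\Delta_n$ in $S^1\times\R$ is the graph of an $n$-valued function $g(\vartheta)$ whose branches $g_i$ have distinct $1$-jets. The Lagrangian cone over $\La_\beta$ is the graph of $d(|q|^2g)$. A Legendrian isotopy identifies the sets of fillings of its two ends, so we are free to choose $g$.

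\begin{lemma}\label{lem:front}
The front can be chosen so that $(g_i-g_j)(g_i-g_j)''<0$ at every critical point of $g_i-g_j$, for all $i\ne j$.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset\R^n$ be the cone of strictly increasing vectors, and fix $v\in\mathcal C$ with $v_i=-v_{n+1-i}$. Start with $g=\vartheta v$, so that $g,g'\in\mathcal C$ for small $\vartheta>0$. For each letter $\sigma_i$ of $\beta$, exchange the slopes of the strands $i,i+1$, wait until they cross, and relabel them. This creates one critical point, a nondegenerate maximum of $g_{i+1}-g_i$, and afterwards $g,g'\in\mathcal C$ again.

After the last letter, continue with $g'\in\mathcal C$ until $g=a(\vartheta)v$ with $a,a'>0$. This is possible because $av-g\in\mathcal C$ for large $a$. Then let $a$ pass through one nondegenerate maximum and return to $0$ with slope $-1$. The front closes up with an $n$-fold crossing. Rescale $\vartheta$ and perturb this crossing to $\Delta_n$.
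\end{proof}

\begin{definition}
A \emph{filling} of $\La_\beta$ is a properly embedded Lagrangian $L\subset\R^4$ with a primitive $u$ of $p\,dq|_L$ such that, outside a compact set, $L$ is the graph of $d(|q|^2g)$ and $u=|q|^2g$. It is \emph{graded} if it has a grading which is standard outside a compact set. It is \emph{spectral} if $\pi|_L$ has finitely many critical points, and near each of them $L$ is a translate of $\{z=w^2+O(|w|^3)\}$ after a real linear change of the base coordinates.\hfill$\Box$
\end{definition}

Near such a critical point, $L$ is generated by a function of $p$. Cutting off its terms of order at least four is a local Hamiltonian isotopy which removes the error term and creates no critical points. The sheets of the front meet transversely, because $L$ is embedded. After a small perturbation, the front of a spectral filling thus has only singularities $A_1^2,A_1^3,D_4^-$, and it is a weave \cite{CZ}.

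Suppose that an immersed filling has a single transverse double point, at which the two values of $u$ agree. In a Darboux chart it is $\{w^2=z^2\}$. For small real $\e$, the curve $\{w^2=z^2+\e\}$ is exact, and cutting off its primitive gives an embedded filling. The fillings obtained for $\e>0$ and $\e<0$ are said to differ by a \emph{Lagrangian disk surgery} \cite{Po,Y}. Moving $\e$ through complex values gives a smooth isotopy between them.

\subsection{Toric charts}\label{ssec:charts}
We recall the facts that we need from \cite{JT,STWZ,CZ,CW,CGGLSS}. Let $Z(\beta)$ be the variety of cyclic sequences of complete flags in $\C^n$ with relative positions given by $\beta\Delta_n$. Then $Z(\beta)=\mathrm{GL}_n\times_H X(\beta)$, where $H$ is the diagonal torus and $X(\beta)$ is the braid variety, which is smooth, affine and irreducible.

Each rank one local system on a graded filling $L$ is quantized by a sheaf on $\R^2\times\R$, whose restriction to a large circle is such a sequence of flags. This gives an open embedding of the stack of local systems into $Z(\beta)/\mathrm{GL}_n$. Its preimage in $X(\beta)$ is an algebraic torus $T_L$, invariant under Hamiltonian isotopy. The fibers of $T_L\to\operatorname{Hom}(H_1(L),\C^*)$ are $H$-orbits.

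If $L$ is spectral, with local branches $u_i$, the sheaf amounts to a family of filtrations $\nu_q:\C^n\setminus0\to\R$. Near any $q$ which is not a branch value, there is a basis $e_i$ such that
\begin{equation}\label{eq:nu}
\nu_q\Big(\sum c_ie_i\Big)=\min\{u_i(q):c_i\neq0\}.
\end{equation}
The points of $Z(\beta)$ which extend to such a family form the dense open set $\mathrm{GL}_n\cdot T_L$.

Finally, $\C[X(\beta)]$ is a factorial cluster algebra, equal to its upper cluster algebra. A Demazure weave gives a spectral filling whose chart is a cluster torus \cite{CGGLSS,C2}.

\subsection{Sheaves and Hamiltonian isotopies}\label{ssec:sheaves}
Here and in Section \ref{sec:area}, sheaves live on $\R^3=\R^2_q\times\R_t$ and have coefficients in $\Bbbk=\Z_2$. A bounded complex $N$ is \emph{$R$-Lipschitz} if its microsupport consists of covectors $\tau(dt-p\,dq)$ with $\tau\ge0$ and $|p|\le R$. We write $\rss(N)\subset\R^4$ for the closure of the set of $(q,p)$ which occur with $\tau>0$.

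Write $y\prec x$ if $t_y<t_x-R|q_x-q_y|$, and $x+c$ for the translate of $x$ by $c$ in the $t$-direction. The $R$-Lipschitz complexes are those pulled back from the topology of downward closed open sets \cite[Sections 3.5, 5.2]{KS}. Hence this class is closed under cones and truncations. For an $R$-Lipschitz sheaf there are restriction maps $N_x\to N_y$ for $y\prec x$, and $N_y=\varinjlim_{x\succ y}N_x$. An element of $N_x$ gives a morphism $P_x\to N$, where $P_x$ is the constant sheaf on the open cone below $x$. A linear form on $N_x$ gives a morphism $N\to Q_x$, where $Q_x$ is the constant sheaf on the closed cone above $x$. Set $(T_cN)_x=N_{x-c}$. For $c\geq0$, restriction defines $\tau_c:N\to T_cN$.

The words \emph{definable} and \emph{constructible} refer to the o-minimal structure $\R_{\rm an,exp}$, which contains smooth bump functions; see \cite{DM,SV}. For a constructible Lipschitz complex $N$, put
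$$V^j(N)_x=H^j_{\{t\ge t_x\}}\big(N|_{\{q_x\}\times\R}\big)_x .$$
There is an exact sequence $V^j(N)_x\to H^j(N)_x\to H^j(N)_{x-0}\to V^{j+1}(N)_x$. Over generic $q$, these groups are supported on finitely many graphs $t=u(q)$, the \emph{sheets} of $N$.

Let $h$ be a $C^2$-small, smooth, definable function on $\R^4$, constant outside a compact set. Let $\varphi_h$ be the symplectomorphism with generating function $h$:
$$\varphi_h(q,p)=(q',p'),\qquad q=q'+\dd_ph(q',p),\quad p'=p+\dd_{q'}h(q',p).$$
A path $\varphi_{h_\sigma}$ has Hamiltonian $\dd_\sigma h_\sigma(q',p)$, with the convention that positive Hamiltonians raise fronts. We use the following standard facts \cite{GKS,GS,Ku}.

\begin{enumerate}[(Q1)]
\item There is an autoequivalence $\Phi_h$ which commutes with $T_c$ and $\tau_c$, preserves constructibility, and satisfies $\rss(\Phi_hN)=\varphi_h(\rss N)$. We have $\Phi_c=T_c$ for constants, and $\Phi_hN\cong N$ if $h$ vanishes near $\rss(N)$.

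\item For $h\le h'$ there are continuation morphisms $\Phi_h\to\Phi_{h'}$. They are compatible with composition and equal $\tau_c$ when $h'=h+c$. Their fibers are exact functors $E_{h,h'}$. If $h'\le h+c$, then $\tau_{2c}$ vanishes on $E_{h,h'}N$. The set $\rss(E_{h,h'}N)$ lies in the support of the Hamiltonian of the linear path from $h$ to $h'$; see also \cite[Proposition 4.5]{Zh}.

\item Let $\Phi$ be a composition of functors $\Phi_h$, and let $\Pi$ be the corresponding image of the zero section. At a generic point of a sheet $u$, the space $V^*(\Phi\Bbbk_{t\ge0})$ is one-dimensional. It lies in the degree $d$ determined by
$$\theta_\Pi=\theta(u)-\pi d.$$
This is the Maslov index rule for simple sheaves \cite[Section 7.5]{KS}.
\end{enumerate}

We also use the rotations $q+ip\mapsto e^{i\alpha}(q+ip)$, which add $2\alpha$ to gradings. After a radial cut-off outside a large ball, they are compositions of maps $\varphi_h$.

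\section{An area bound for Lagrangian planes}\label{sec:area}

In this section we prove Theorem \ref{thm:area}. We quantize a sequence of planes and work modulo sequences of sheaves of bounded size. In this quotient, displaceability forces the sheaves to be torsion, whereas the bound on the angle excludes torsion. Subsection \ref{ssec:length} contains the local estimate behind the latter claim, and Subsection \ref{ssec:negligible} constructs the quotient.

\subsection{A maximum principle for lengths}\label{ssec:length}
For a compactly supported constructible Lipschitz sheaf $N$, set
$$\ell_N(q)=\int\dim N_{(q,t)}\,dt.$$
This is a definable Lipschitz function. With $v^j=\dim V^j$, for generic $q$ we have $\ell_N=\sum(v^1-v^0)\,u$, summed over the sheets.

\begin{definition}
Let $\sX,\sY$ be constructible $R$-Lipschitz complexes with compact support over $\{|q|<R\}$. The pair $(\sX,\sY)$ is \emph{good} if:
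\begin{enumerate}[(a)]
\item the sets $\rss(\sX)$ and $\rss(\sY)$ are finite over all but finitely many $q$;
\item at a generic point of any sheet $u$, we have $V^j(\sX)=0$ for $j>2$, and $V^2(\sX)=0$ if $\Delta u<0$;
\item at a generic point of any sheet $u$, we have $V^j(\sY)=0$ for $j<0$, and $V^0(\sY)=0$ if $\Delta u>0$.\hfill$\Box$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:length}
Let $(\sX,\sY)$ be a good pair. Then $\sX$ lies in degrees $\le1$ and $\sY$ in degrees $\ge0$. Set $A=H^1(\sX)$ and $B=H^0(\sY)$. Let $a:A\to Q$ and $b:P\to B$ be morphisms, where $P=\bigoplus P_x$ and $Q=\bigoplus Q_x$ have $r$ summands in total, with vertices over $\{|q|<R\}$. Then the image $I$ of any morphism $\ker a\to\operatorname{coker}b$ satisfies $\ell_I\le2R^2r$.
\end{lemma}

\begin{proof}
Over generic $q$, the vertical restriction maps of $H^j(\sX)$ are surjective for $j\ge2$, and those of $H^j(\sY)$ are injective for $j<0$. By compactness of the supports, these sheaves vanish over generic $q$. They vanish everywhere because $N_y=\varinjlim_{x\succ y} N_x$.

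Put $B'=\im b$, $A'=\im a$ and $N=I\oplus B'\oplus A'$. Let $q^1,\dots,q^r$ be the projections of the vertices. We claim that
\begin{equation}\label{eq:subharmonic}
\ell_N+R\sum_j|q-q^j|\quad\text{is subharmonic.}
\end{equation}
Since $\ell_N$ vanishes on $\{|q|=R\}$, the lemma then follows from the maximum principle. We first bound the pointwise Laplacian, and then show that all corners of $\ell_N$ are convex.

\emph{Sheets.} On sheaves, $V^0$ is left exact and $V^1$ is right exact. We have $V^0(B)=V^0(\sY)$ and $V^1(A)=V^2(\sX)$. The long exact sequences give
\begin{align*}
v^0(I)&\le v^0(B)+v^1(P),& v^0(B')&\le v^0(B),& v^0(A')&\le v^0(Q),\\
v^1(I)&\le v^1(A)+v^0(Q),& v^1(A')&\le v^1(A),& v^1(B')&\le v^1(P).
\end{align*}
The sheets of $P$ have $\Delta u=-R/|q-q^j|$ and those of $Q$ have $\Delta u=R/|q-q^j|$. So $v^0(N)\le v^0(Q)$ where $\Delta u>0$, and $v^1(N)\le v^1(P)$ where $\Delta u<0$. Thus $\Delta\ell_N\ge-\sum_jR/|q-q^j|$ almost everywhere.

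\emph{Corners.} Restrict all sheaves to the vertical plane over a generic line parallel to a coordinate axis. Use coordinates $(y,t)$ centered at an arbitrary point of this plane. For $\xi\in\R$, let $M^j$ be the stalk at the origin of the local cohomology $H^j_{\{t\ge\xi y\}}$, and let $m^j=\dim M^j$. A small half disk $\{t<\xi y\}$ retracts to an open arc, compatibly with a stratification. Hence $M^j$ vanishes on constructible sheaves unless $0\le j\le2$. Computing the Euler characteristic on this arc gives, for generic $\xi$,
$$\chi(\xi):=m^0-m^1+m^2=\text{const}+\sum(v^1-v^0).$$
The sum runs over the half-sheets issuing from the origin below the line $t=\xi y$. These are the right half-sheets of slope less than $\xi$ and the left half-sheets of slope greater than $\xi$. Moreover $\chi(\xi)=0$ for $|\xi|>R$. Integration by parts shows that the origin contributes $-\int\chi(\xi)\,d\xi$ to the jump of $\dd_y\ell_N$ at $y=0$.

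By (a), for generic $\xi$ the functors $M^j$ vanish on $\sX$ and $\sY$. They also vanish on $P$ and $Q$. In particular $M^0(B)=0$ and $M^2(A)=M^3(\sX)=0$. Since $M^0$ is left exact and $M^2$ is right exact, both vanish on $B'$ and on $A'$. Furthermore
$$m^0(I)\le m^0(B/B')\le m^1(B'),\qquad m^2(I)\le m^2(\ker a)\le m^1(A').$$
So $\chi(\xi)\le0$ for the sheaf $N$, and all jumps of $\dd_y\ell_N$ are nonnegative.

By definability, $\dd_y\ell_N$ has uniformly bounded variation along these lines, and $\ell_N$ is piecewise $C^2$ on each of them. By Fubini's theorem, the distributional Laplacian of $\ell_N$ is at least its pointwise Laplacian. This proves \eqref{eq:subharmonic}.
\end{proof}

\subsection{Negligible sequences}\label{ssec:negligible}
Let $\mathcal D$ be the triangulated category of sequences $N=(N_k)$ of complexes with a common Lipschitz constant and a common range of degrees. We usually omit the index $k$. For a complex $N$, put
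$$r_\e(N)=\sup_{x\in\R^3}\ \sum_{j\in\Z}\operatorname{rank}\big(H^*(N)_{x+j\e}\to H^*(N)_{x+(j-1)\e}\big).$$
A sequence is \emph{negligible} if $\sup_kr_\e(N_k)<\infty$ for every $\e>0$. An exact triangle $N'\to N\to N''$ gives $r_{2\e}(N)\le r_\e(N')+r_\e(N'')$, so negligible sequences form a thick subcategory. It is closed under truncations and under subquotients of Lipschitz sheaves. Let $\cQ$ be the Verdier quotient of $\mathcal D$ by this subcategory.

\begin{lemma}\label{lem:invariance}
The functors $\Phi_h$ preserve negligible sequences. Hence $\Phi_h$ and $E_{h,h'}$ act on $\cQ$.
\end{lemma}

\begin{proof}
It suffices to treat a negligible sequence of sheaves $N$. Choose a disk $K\subset\R^2$ whose interior contains $\pi(\operatorname{supp}dh)$. Outside $K$ the functor $\Phi_h$ is a translation, and over $K$ the complex $\Phi_hN$ depends only on $N|_{K\times\R}$.

Fix $\e>0$ and a lattice $\Gamma\subset\R^3$ with a basis $e_1,e_2,e_3\prec0$ whose sum is $(0,0,-\e)$. Let $N'\subset N$ be the image of $\tau_\e:T_{-\e}N\to N$. Let $N''$ be the sheaf whose stalk on the cube $v+\sum(0,1]e_i$ is $N'_v$, for $v\in\Gamma$, with the induced restriction maps. The kernel and cokernel of the natural morphism $N''\to N$ are killed by $\tau_{2\e}$. So the cone of $\Phi_hN''\to\Phi_hN$ is killed by $\tau_{4\e}$.

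Over $K$, the sheaf $N''$ is an iterated extension of at most $Cr_\e(N)$ constant sheaves on cubes, with $C$ independent of $k$. There are finitely many such cubes up to vertical translation, and $\Phi_h$ sends each of them to a constructible complex with compact support. Therefore the sum of the dimensions of the stalks of $\Phi_hN''$, along any vertical progression of step $4\e$ over $K$, is uniformly bounded. Thus $r_{8\e}(\Phi_hN)$ is bounded.
\end{proof}

\begin{lemma}\label{lem:vanishing}
Let $\sX,\sY\in\mathcal D$ be such that $(\sX_k,\sY_k)$ is a good pair for all $k$, with a common $R$. Then $\operatorname{Hom}_{\cQ}(\sX[1],\sY)=0$.
\end{lemma}

\begin{proof}
Represent a morphism by a roof $\sX[1]\to\sY'\leftarrow\sY$, where the second arrow has negligible cone. Increase $R$ so that $\sY'$ is $R$-Lipschitz. The negative cohomology sheaves of $\sY'$ are negligible, so we may truncate and assume that $\sY'$ lies in degrees $\geq0$. The first arrow then factors through a morphism $A\to H^0(\sY')$, where $A=H^1(\sX)$. It suffices to prove that its image is negligible.

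Let $B_0$ be the kernel of $B=H^0(\sY)\to H^0(\sY')$, and let $A_0\subset A$ be the preimage of $B/B_0$. The sheaves $B_0$ and $A/A_0$ are negligible. It remains to show that the image $I_0$ of $A_0\to B/B_0$ is negligible.

Fix $\e>0$. Choose a product lattice $\Gamma$ containing $(0,0,\e/2)$, so fine that every $x$ admits $v\in\Gamma$ with $v\prec x$ and $x-\e\prec v-\e/2$. For $Z=B_0$ or $Z=A/A_0$, the map $Z_x\to Z_{x-\e}$ then factors through $Z_v\to Z_{v-\e/2}$. The sum over $v\in\Gamma$ of the ranks of these last maps is bounded in $k$. Choose bases of their images when $Z=B_0$, and of the images of their transposes when $Z=A/A_0$. We obtain morphisms $b:P\to T_\e B$ and $a:T_{-\e}A\to Q$, with a bounded number of cones, such that
$$\tau_\e(B_0)\subset\im b\subset T_\e B_0,\qquad T_{-\e}A_0\subset\ker a,\qquad\tau_\e(\ker a)\subset A_0 .$$
Let $I$ be the image of the composition
$$\ker a\xrightarrow{\tau_\e}A_0\longrightarrow B/B_0\xrightarrow{\tau_\e}\operatorname{coker}b .$$
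Lemma \ref{lem:length}, applied to $(T_{-\e}\sX,T_\e\sY)$, bounds $\ell_I$ uniformly in $k$. The rank of $(I_0)_{x+\e}\to(I_0)_{x-\e}$ is at most $\dim I_x$. Hence $r_{3\e}(I_0)\le\e^{-1}\sup\ell_I$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:area}}
Suppose that $\Pi_k$ is a sequence as in the statement and that the areas $a_k$ of $\Pi_k\cap\B$ tend to infinity. By $C^1$-approximation, we may assume that $\Pi_k$ is the image of the zero section under a composition of maps $\varphi_h$ with $h$ definable and supported in $\B$, and that $|\theta_{\Pi_k}-\theta|<\pi/3$. Let $\sF_k$ be the image of $\Bbbk_{t\ge0}$ under the corresponding functor. By (Q3), these complexes have a common range of degrees, so $\sF=(\sF_k)\in\mathcal D$.

\emph{Step 1: torsion.} Choose a compactly supported, smooth, definable function $f\ge0$ on $\R^2$ such that the graph of $df$ misses $\overline\B$. Put $\sS=\Bbbk_{t\ge f}$. For $e\ge\max f$, the morphism $\tau_e$ of $\Bbbk_{t\geq0}$ factors through $\sS$. By (Q1), it follows that $\tau_e:\sF\to T_e\sF$ factors through the constant sequence $\sS$. Let $\sG$ be the cone of $\sS\to T_e\sF$. The morphism $\iota:T_e\sF\to\sG$ satisfies $\iota\circ\tau_e=0$.

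\emph{Step 2: localization.} Cover $\overline\B$ by balls $U_1,\dots,U_m$ such that $\theta$ differs by less than $\pi/20$ from a constant $\theta_i$ on the concentric ball $4U_i$. Choose a smooth definable partition of unity $\rho_0,\dots,\rho_m$, where $\rho_0$ vanishes near $\overline\B$ and $\rho_i$ is supported in $U_i$ for $i\geq1$. Choose smooth definable functions $0\le\chi_i\le1$, equal to $1$ on $2U_i$ and supported in $3U_i$. For small $\delta>0$ put
$$h_{-1}=0,\qquad h_i=\delta(\rho_0+\dots+\rho_i),\qquad\sX_i=E_{h_{i-1},h_i}\sF,\qquad\sY_i=E_{0,2\delta\chi_i}\sF .$$
We fix $\delta$, independently of $k$, so small that $\rss(\sX_i)\subset U_i$ and $\rss(\sY_i)\subset3U_i$ for $i\ge1$, and that all the Lagrangians $\varphi_h(\Pi_k)$ used below have angle within $13\pi/30$ of $\theta_i$ on $3U_i$. The sequence $\sX_0$ is negligible, since it is killed by $\tau_{2\delta}$ and has at most two simple sheets over each $q$.

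Let $i\geq1$. Apply a rotation with $\theta_i+2\alpha$ close to $-\pi/2$, so that these angles lie in $(-\pi,0)$. By (Q3), a sheet of a rotated $\Phi_h\sF$ which comes from $3U_i$ has either degree $0$ and $\Delta u<0$, or degree $1$ and $\Delta u>0$. Both $\sX_i$ and $\sY_i$ are fibers of morphisms between such complexes, so after the rotation they satisfy (b) and (c).

Condition (a) holds for all $k$ if $\alpha$ is generic. Indeed, a Lagrangian plane fails to be transverse to the rotated vertical plane for at most two values of $\alpha$ modulo $\pi$. So for generic $\alpha$ the critical locus of $\pi$ on each of our definable Lagrangians has dimension at most one, and it contains only finitely many infinite fibers. Lemmas \ref{lem:invariance} and \ref{lem:vanishing} now give
\begin{equation}\label{eq:local}
\operatorname{Hom}_\cQ(\sX_i[1],T_c\sY_i)=0\qquad\text{for all }c\in\R .
\end{equation}

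\emph{Step 3: absence of torsion.} Let $i\ge1$ and $h=2\delta\chi_i$. Since $h=2\delta$ near $\rss(\sX_i)$, property (Q2) identifies $\sX_i\to\Phi_h\sX_i$ with $\tau_{2\delta}$, which is zero. By naturality, any morphism $\sX_i[1]\to T_c\sG$ in $\cQ$ becomes zero in $\Phi_hT_c\sG$. So it lifts to $E_{0,h}T_c\sG$. This object is isomorphic to $T_{c+e}\sY_i$ in $\cQ$, because $E_{0,h}\sS$ is a fixed constructible complex with compact support. By \eqref{eq:local}, we obtain $\operatorname{Hom}_\cQ(\sX_i[1],T_c\sG)=0$. The same holds for $i=0$.

It follows that each map
$$\operatorname{Hom}_\cQ(\Phi_{h_i}\sF,T_c\sG)\longrightarrow\operatorname{Hom}_\cQ(\Phi_{h_{i-1}}\sF,T_c\sG)$$
is injective. As $h_m=\delta$, precomposition with $\tau_\delta$ is injective on morphisms from any translate of $\sF$ to $\sG$. Iterating, $\iota\circ\tau_e=0$ implies $\iota=0$ in $\cQ$. Thus $T_e\sF$ is a retract of $\sS$ in $\cQ$. Consequently $N_i:=E_{0,\delta\rho_i}\sF$ is negligible for all $i\ge1$.

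\emph{Step 4: the area.} Let $N_i^\alpha$ be the rotation of $N_i$ by a fixed angle $\alpha$. Let $H_\sigma\ge0$ be the Hamiltonian of the path $\varphi_{\sigma\delta\rho_i}$, and put $\Pi_k^\sigma=\varphi_{\sigma\delta\rho_i}(\Pi_k)$. The front moves vertically with speed $H_\sigma$, and a sheet of degree $d$ is oriented by $(-1)^ddq_1\wedge dq_2$. Therefore
\begin{equation}\label{eq:euler}
\int_{\R^3}\chi\big((N_i^\alpha)_x\big)\,dx=\int_0^1\!\!\int_{\Pi_k^\sigma}H_\sigma\,(e^{i\alpha})^*(dq_1\wedge dq_2)\,d\sigma .
\end{equation}
Over a generic $q$, the cohomology of $N_i^\alpha$ is a sum of constant sheaves on intervals. Their total length is at most $\e\,r_\e(N_i^\alpha)$ plus $\e$ times the number of sheets. The integral over $q$ of the number of sheets is at most $C(a_k+1)$. By Step 3 and Lemma \ref{lem:invariance}, the absolute value of \eqref{eq:euler} is at most $C_\e+C\e a_k$. Here $C$ is independent of $\e$ and $k$, and $C_\e$ is independent of $k$.

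Subtract the identities \eqref{eq:euler} for $\alpha=-\theta_i/2$ and $\alpha=(\pi-\theta_i)/2$. Since $\Re\Omega=dq_1\wedge dq_2-dp_1\wedge dp_2$, the form on the right becomes $\Re(e^{-i\theta_i}\Omega)$. On the support of $H_\sigma$, it restricts to at least $\cos(13\pi/30)$ times the area form. For small $\delta$, we have $H_\sigma\ge\delta/2m$ on the image of $\{\rho_i\ge1/m\}$, and these sets cover $\B$. Summing over $i$ and changing the constants, we get $a_k\le C_\e+C\e a_k$. Taking $\e<1/2C$ bounds $a_k$, a contradiction.\hfill$\Box$

\section{Lagrangian fillings are weaves}

For a smooth compactly supported function $\theta$ on $\R^4$, let $J_\theta$ be the orthogonal almost complex structure with fundamental form $\Re(e^{-i\theta}\Omega)$. Its complex lines at $x$ are the oriented Lagrangian planes of angle $\theta(x)$. The structure $J_0$ has holomorphic coordinates $(z,w)$, so $J_\theta$ extends to $\C_z\times\C\mathbb P^1_w$.

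\begin{prop}\label{prop:foliation}
For $\sigma\in[0,1]$ and $a\in\C$, there is a unique $J_{\sigma\theta}$-holomorphic sphere $S_{\sigma,a}$ through $(a,\infty)$ in the class of $\{a\}\times\C\mathbb P^1$. These spheres are the fibers of a smooth family of fibrations $\pi_\sigma:\C\times\C\mathbb P^1\to\C$.
\end{prop}

\begin{proof}
Let $\theta$ be supported over $\{|z|<R_0\}$. For $|a|\ge R_0$ the standard spheres are holomorphic. By adjunction and positivity of intersections \cite{MS}, spheres in this class are embedded and pairwise disjoint, and they meet $\{w=\infty\}$ once and transversely. In particular, those with $|a|\le R_0$ lie over $\{|z|\le R_0\}$. They are automatically regular, also with the point constraint, and their nonzero infinitesimal deformations have no zeros \cite{HLS}. None of these facts requires a taming form. So the set of $\sigma$ for which all $S_{\sigma,a}$ exist is open, and for such $\sigma$ they form a fibration.

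Suppose that they exist for $\sigma<\sigma_*$. Let $|a|\le R_0$. Over $\{|w|>R_1\}$, with $R_1$ large, $S_{\sigma,a}$ is the graph of a holomorphic function $z(w)$ bounded by $R_0$. The surface $S_{\sigma,a}\cap\R^4$ is a Lagrangian plane, so this end has the form $q=\nabla G(p)$ with $G$ single-valued. Normalize $G$ to vanish at a fixed point, and cut it off on $\{R_2\le|p|\le2R_2\}$. By the Cauchy estimates, the Hessian of the result is $O(R_0/R_2)$ there.

For large $R_2$ we obtain a connected family of embedded Lagrangian planes which agree with $\{q=0\}$ outside a fixed ball. The family contains $\{q=0\}$ itself, so each member is the image of this plane under a Hamiltonian isotopy supported in a fixed ball. After a constant normalization, their angles are within $\pi/8$ of $\sigma\theta$, and hence within $\pi/4$ of $\sigma_*\theta$ for $\sigma$ near $\sigma_*$. Rotate $\{q=0\}$ to the zero section and apply Theorem \ref{thm:area}. We conclude that the areas of the spheres $S_{\sigma,a}$ stay bounded as $\sigma\to\sigma_*$.

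By Gromov compactness, a subsequence converges to a stable curve. Exactly one of its nonconstant components meets $\{w=\infty\}$. Any other lies in $\R^4$ and is null-homologous. If there were others, one of them would intersect the main component, contradicting positivity of intersections. So $S_{\sigma_*,a}$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weave}]
Let $L$ be a graded filling, conical over a neighborhood of $\{|q|\ge R_0\}$. Approximate the Cauchy data of the branches $u_i$ on $\{|q|=R_0\}$ by real analytic data, extend harmonically, and cut off. This $C^1$-small change is a Hamiltonian isotopy, after which the $u_i$ are harmonic near this circle. Since $L$ is graded, $\theta_L$ vanishes there. Extend $\theta_L$ from $L\cap\{|q|\le R_0\}$ to a function $\theta$ compactly supported in $\{|q|<R_0\}$. Then this part of $L$ is $J_\theta$-holomorphic.

The maps $\pi_\sigma$ of Proposition \ref{prop:foliation} restrict to Lagrangian fibrations of $\R^4$ by planes. They equal $\pi$ for $\sigma=0$ and over $\{|q|\ge R_0\}$. Their differentials are bounded, since they extend to $\C\times\C\mathbb P^1$. So the commuting Hamiltonian flows of the two components of $\pi_\sigma$ are complete, and they act simply transitively on each fiber.

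Choose a smooth family of sections of $\pi_\sigma$, equal to the zero section for $\sigma=0$ and over $\{|q|\geq R_0\}$. The pullback of the symplectic form by a section has integral zero, so it has a primitive supported in $\{|q|\leq R_0\}$. Translating by this primitive, we make the sections Lagrangian. Action-angle coordinates give a path of symplectomorphisms $\psi_\sigma$ of $\R^4$ with $\pi\circ\psi_\sigma=\pi_\sigma$, equal to the identity for $\sigma=0$ and over $\{|q|\ge R_0\}$. Cutting off its Hamiltonian, we see that $L$ is compactly supported Hamiltonian isotopic to $L'=\psi_1(L)$.

Over $\{|q|\le R_0\}$, both $L'$ and the cotangent fibers are holomorphic for $(\psi_1)_*J_\theta$, and no component of $L'$ lies in a fiber. So the critical points of $\pi|_{L'}$ are isolated tangencies of finite order. At such a point, choose a linear coordinate $z$ on the base which is complex on the normal space of the fiber. The dual coordinate $w$ is complex on the fiber, because the almost complex structure reverses the symplectic form. By the similarity principle, $L'$ is a translate of $\{z=cw^m+O(|w|^{m+1})\}$, with $c\ne0$ and $m\ge2$. Cut off the higher terms of its generating function, and then perturb it near the origin to $z=c(w^m-\e w)$. The resulting filling is spectral.
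\end{proof}

\section{Connecting Lagrangian fillings by surgeries}

In this section we prove Theorems \ref{thm:main} and \ref{thm:cluster}. Subsection \ref{ssec:equation} sets up a boundary value problem, and Subsection \ref{ssec:lemmata} describes its solutions.

\subsection{A Dirichlet problem}\label{ssec:equation}
Let $L_0,L_1$ be spectral fillings. By Lemma \ref{lem:front}, there is $\kappa>0$ such that $\kappa^2(g_i-g_j)+(g_i-g_j)''$ and $g_i-g_j$ have opposite signs at each critical point of $g_i-g_j$. After a radial diffeomorphism of the base and a rescaling of $g$, both fillings are given over $\{|z|\ge1/2\}$ by the branches
$$u_i^0=e^{\kappa s}g_i(\vartheta).$$
By local Hamiltonian isotopies and isotopies of the base, we may assume that both are holomorphic in $(z,w)$ near their branch points. Then $\Delta u$ is a smooth function on each of them.

Choose a smooth function $F_0(q,p)$ which restricts to $\Delta u$ on $L_0$ and is bounded, with all its derivatives, over compact subsets of the base. We require that
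\begin{equation}\label{eq:monotone}
F_0\text{ is nonincreasing in the radial component of }p\text{ for }s\ge0 .
\end{equation}
This is possible locally in $q$: when two covectors $du_i^0$ have the same angular component, the one with the larger radial component has the strictly smaller Laplacian. A partition of unity in $q$ then gives $F_0$. Choose $F_1$ which restricts to $\Delta u$ on $L_1$, with $F_1-F_0$ compactly supported over $\{|z|<1\}$.

Let $D=\{s\le S\}$, with $S>1$ to be fixed. Define a weight $\mu(q)$ by $\mu=1+\sup|F_1-F_0|$ for $s\le0$ and $\mu=e^{-2s}/S$ for $s>0$. There is a radial function $\psi_0\ge0$ on $D$, vanishing on $\dd D$, such that
\begin{equation}\label{eq:barrier}
\Delta\psi_0+\mu<F_0(q,p+d\psi_0)-F_0(q,p)\quad\text{for all }p,\qquad|\dd_s\psi_0|\le c-1,
\end{equation}
where $c$ does not depend on $S$. Indeed, for $s\le0$ take $\psi_0=\text{const}-e^{b|z|^2}$ with $b$ large. For $s\ge0$, by \eqref{eq:monotone} it suffices to continue with $\dd_s^2\psi_0<-1/S$, and this can be done while $\dd_s\psi_0$ changes by at most $2$.

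On $\dd D$, the covectors $du_i^0=e^{\kappa S}(\kappa g_i\,ds+g_i'\,d\vartheta)$ are separated by a distance of order $e^{\kappa S}$. We fix $S$ so large that $c$ is very small compared with this distance.

Let $\mathcal B$ be the separable Banach space of $C^{10}$ functions on $T^*D$ which vanish at infinity with their derivatives. Put
$$\cU=\{F\in F_0+\mathcal B:\ \sup|F-F_0|/\mu<1\}.$$
This is a convex open set containing $F_0$ and $F_1$.

\begin{definition}
An \emph{$F$-curve} is an $n$-sheeted holomorphic branched cover $z:C\to D$, unramified over $\dd D$, with functions $w$ and $u$ on $C$ such that
\begin{equation}\label{eq:curve}
du=\Re(w\,dz),\qquad\bar\dd w=\tfrac12F(z,w)\,d\bar z,
\end{equation}
and such that $u_i=u_i^0$ and $|\dd_s(u_i-u_i^0)|<c$ on $\dd D$. We say that it is:
\begin{itemize}
\item \emph{balanced} if $u$ is constant on the fibers of $(z,w)$;
\item \emph{smooth} if $z$ has simple ramification and $(z,w)$ is an embedding;
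\item \emph{nodal} if it is balanced, $z$ has simple ramification, and $(z,w)$ is an immersion whose only multiple point is a transverse double point between unramified points.\hfill$\Box$
\end{itemize}
\end{definition}

On each branch, \eqref{eq:curve} reads $\Delta u=F(q,du)$. A smooth $F$-curve determines a spectral filling up to Hamiltonian isotopy: extend $u_i-u_i^0$ beyond $\dd D$ with compact support and with gradient less than $c$ in the coordinates $(s,\vartheta)$. (The curves have finite regularity, and we smooth them when needed.) Let $\cU^{sm}\subset\cU$ be the set of those $F$ which admit a smooth $F$-curve. It contains $F_0$ and $F_1$, with fillings $L_0$ and $L_1$.

\subsection{Lemmata on $F$-curves}\label{ssec:lemmata}
The \emph{heights} of an $F$-curve are the values $u_{(1)}\le\dots\le u_{(n)}$ of $u$ over a point $q$. We write $\|F\|_q=\sup_p|F(q,p)|$.

\begin{lemma}\label{lem:comparison}
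Let $C,C'$ be smooth curves for $F,F'\in\cU$. Let $G\in\cU$, and let $\psi\ge0$ be a $C^2$ function on $D$ with
$$\Delta\psi+\|F-G\|_q+\|F'-G\|_q<G(q,p+d\psi)-G(q,p)\qquad\text{for all }q,p.$$
Then $|u_{(k)}-u'_{(k)}|\le\psi$ for all $k$.
\end{lemma}

\begin{proof}
Since $Z(\beta)$ is irreducible, some sequence of flags on $\dd D$ extends over both curves. Let $\nu,\nu'$ be the filtrations \eqref{eq:nu}, and put
$$d(q)=\sup_{v\neq0}\big(\nu_q(v)-\nu'_q(v)\big).$$
This function is Lipschitz and vanishes on $\dd D$. Away from the branch values, it is locally the maximum of the functions $u_i-u'_j$ over the pairs for which $e_i$ has a nonzero $e'_j$-component. Comparing dimensions in the two filtrations gives $u_{(k)}-u'_{(k)}\le d$. By symmetry, it suffices to prove $d\le\psi$.

Let $K$ be a Lipschitz constant for $G$ in $p$. For each branch value $a$, choose a function $\phi_a\ge0$ of $\varrho=|q-a|$ with derivative $-e^{K\varrho}/\varrho$. The sum $\phi=\sum\phi_a$ tends to $+\infty$ at the branch values and satisfies $\Delta\phi+K|d\phi|\le0$.

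Suppose that $d-\psi-\e\phi$ has a positive maximum. It is attained at an interior point which is not a branch value. At that point some $u_i-u'_j-\psi-\e\phi$ has a local maximum. With $p=du'_j$, we get
\begin{align*}
\Delta\psi+\e\Delta\phi&\ge F(q,p+d\psi+\e\,d\phi)-F'(q,p)\\
&\ge G(q,p+d\psi)-G(q,p)-\e K|d\phi|-\|F-G\|_q-\|F'-G\|_q .
\end{align*}
This contradicts the hypothesis. Now let $\e\to0$.
\end{proof}

We record two consequences. First, take $C'=L_0$, $G=F_0$ and $\psi=\psi_0$. By \eqref{eq:barrier}, every smooth $F$-curve with $F\in\cU$ satisfies the improved bound
\begin{equation}\label{eq:boundary}
|\dd_s(u_i-u_i^0)|\le c-1\quad\text{on }\dd D .
\end{equation}
Second, take for $\psi$ small multiples of a positive function satisfying $\Delta\psi+K|d\psi|<-1$. This gives:
\begin{enumerate}
\item[(U)] If $F_k,F'_k$ converge uniformly to $G\in\cU$, then the differences between the heights of smooth curves for $F_k$ and $F'_k$ tend to zero. In particular, a smooth $F$-curve is unique.
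\end{enumerate}

\begin{lemma}\label{lem:compact}
Let $F_k\to F$ in $\cU$, and let $C_k$ be smooth $F_k$-curves. A subsequence converges to a balanced $F$-curve. The convergence is uniform for the heights and for the symmetric functions of the $w_i$, and it is $C^2$ for the branches $w_i$ away from finitely many interior points.
\end{lemma}

\begin{proof}
The power sums $\varsigma_j=\sum_iw_i^j$ satisfy $\dd_{\bar z}\varsigma_j=\frac j2\sum_iw_i^{j-1}F_k(z,w_i)$, and their boundary values are bounded. Let $W=\sup|w|$. The Cauchy formula gives $\sup|\varsigma_j|\le C(1+W^{j-1})$ for $1\le j\le n$. Since $W\le C\max_j\sup|\varsigma_j|^{1/j}$, the number $W$ is bounded.

So $\varsigma_j$ is the sum of a uniformly H\"older function and a bounded holomorphic function. On $\dd D$, the $w_i$ are very close to those of $L_0$, relative to their separation. By the Poisson formula, the $w_i$ remain separated on a collar of uniform width. There they solve \eqref{eq:curve} with the totally real boundary condition $\dd_\vartheta u_i=\dd_\vartheta u_i^0$. Elliptic estimates give subsequential convergence up to the boundary, and \eqref{eq:boundary} passes to the limit.

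The discriminant $\delta=\prod_{i<j}(w_i-w_j)^2$ satisfies $|\dd_{\bar z}\delta|\le C|\delta|$. By the similarity principle, the limit of the discriminants has finitely many zeros, each of positive order. Away from them, the branches converge in $C^2$. The limiting cover extends to a branched cover of $D$. The function $w$ is bounded, so it extends to a solution of \eqref{eq:curve}.

Let $x$ be a point of the image of the limit. Take a small bidisk around $x$ in which the curves are proper over the base disk. Its intersection with $C_k$ is connected for large $k$. Otherwise two disjoint parts would converge to curves through $x$, contradicting positivity of intersections. The branches of $u$ are uniformly Lipschitz, so the oscillation of $u$ on this connected set is at most a constant times the radius of the base disk. Hence the limit is balanced.
\end{proof}

\begin{lemma}\label{lem:ift}
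Let $C$ be an immersed $F$-curve. For $F'$ near $F$ there is a unique $F'$-curve $C_{F'}$ near $C$, and its dependence on $F'$ is $C^1$. In particular, $\cU^{sm}$ is open, and the Hamiltonian isotopy class of the filling is locally constant on it.
\end{lemma}

\begin{proof}
Consider the almost complex structure whose $(1,0)$-forms are $dz$ and $dw-\frac12F\,d\bar z$. The real part of their wedge product is the symplectic form, up to sign. So a Lagrangian surface is holomorphic exactly when the imaginary part vanishes on it, which is one scalar equation.

Take a Weinstein neighborhood of the immersion whose fibers near $\dd C$ are vertical. The nearby exact Lagrangians with the same boundary values of $u$ are the graphs of $df$ with $f|_{\dd C}=0$. The equation for $f$ is elliptic and involves only derivatives of $f$. Its linearization is the Laplacian of $C$ plus a first order term. By the maximum principle, this is an isomorphism $C^{3,\alpha}_0(C)\to C^{1,\alpha}(C)$, where the subscript denotes zero boundary values. The implicit function theorem applies.
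\end{proof}

\begin{lemma}\label{lem:wall}
Suppose that $F\in\cU$ admits a nodal curve $C$. Then $F$ has a neighborhood which is divided by a $C^1$ hypersurface into two connected open sets, both contained in $\cU^{sm}$. Their fillings differ by a Lagrangian disk surgery.
\end{lemma}

\begin{proof}
Place the node over $z=0$. Its two branches $u_1,u_2$ have the same $1$-jet and the same Laplacian there. After a rotation, $u_1-u_2=\Re(bz^2)+O(|z|^3)$ with $b>0$. For $F'$ near $F$, let $a(F')$ be the value of $u_1-u_2$ at the double point of $C_{F'}$. We can add to $u_1$ a small function which is constant near the node, and adjust $F$ away from the node. Hence $da\ne0$. For a suitable small neighborhood $O$ of $F$, the two sets $O^\pm=O\cap\{\pm a>0\}$ are connected.

\emph{Step 1: straightening the node.} Call $(F,C)$ \emph{standard} if, near the node, $F$ is constant and $u_1,u_2$ are quadratic. Cut off the terms of order at least three of $u_1,u_2$ in a disk of radius $\eta$. This changes their Laplacians by $O(\eta)$, and not at all at the node. Since the branches are transverse, we can absorb the change into $F$. We can then make $F$ constant near the node without changing it along the curve. This gives a path of nodal pairs from $(F,C)$ to a standard pair, along which $F$ changes by $O(\eta)$ in the uniform norm. For small $\eta$, the path stays in $\cU$.

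\emph{Step 2: resolving a standard node.} In the standard case, $w=w_*(z)\pm bz$ near the node, with $w_*$ real affine. For real $\e$, the curve
\begin{equation}\label{eq:neck}
(w-w_*)^2=b^2z^2+\e
\end{equation}
is exact and solves the same equation. On a fixed small annulus, a suitable primitive has branches
$$u_{1,2}\pm\frac{\e}{4b}\log\frac1{|\e|}+O(\e),$$
where the error is $O(\e)$ with all derivatives. Cutting off gives a smooth curve for a function $F_\e$, and $F_\e\to F$ in $\cU$.

Now keep the node, and add to $u_{1,2}$ only the two constants above, with the same cut-off. This gives an immersed curve for a function $F_\e+O(\e)$. Since $a$ is $C^1$,
$$a(F_\e)=\frac{\e}{2b}\log\frac1{|\e|}+O(\e).$$
So one resolution occurs in $O^+$ and the other in $O^-$.

\emph{Step 3: each side is contained in $\cU^{sm}$ or disjoint from it.} Let $(F,C)$ be any nodal pair. We show that $\cU^{sm}\cap O^\pm$ is closed in $O^\pm$ when $O$ is small. By Steps 1 and 2, $C$ is a limit of smooth curves for functions converging uniformly to $F$. By (U) and Lemma \ref{lem:compact}, every sequence of smooth $F_k$-curves with $F_k\to F$ in $\cU$ converges to $C$.

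Suppose that closedness fails for arbitrarily small $O$. Then there are $F_k\to F$ with $a(F_k)\ne0$, and balanced non-smooth $F_k$-curves $C_k$ which are limits of smooth curves. They also converge to $C$. Near a ramification point of $C$, the discriminant of the two nearby branches of $C_k$ has one simple zero, so $C_k$ is smooth there. Near the node, it has two zeros counted with multiplicity. They must coincide, as $C_k$ is not smooth. So $C_k$ consists of two transverse graphs near the node, and elliptic estimates give $C_k\to C$ as immersions. By Lemma \ref{lem:ift}, $C_k=C_{F_k}$. Since $C_k$ is balanced, $a(F_k)=0$, a contradiction.

Along the path of Step 1, the corresponding sides of nearby pairs overlap. By Step 3, the property that a side lies in $\cU^{sm}$ is constant along the path, and so is the isotopy class of its filling. Step 2 verifies the statement at the end of the path.
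\end{proof}

\begin{lemma}\label{lem:generic}
Let $\mathcal Z\subset\cU$ be the set of those $F$ which admit a balanced curve that is neither smooth nor nodal. Then $\mathcal Z$ is contained in a countable union of images of $C^1$ Fredholm maps of index at most $-2$, defined on separable Banach manifolds.
\end{lemma}

\begin{proof}
Fix a topological type of branched cover $C\to D$. Let $k$ be its number of components, $b$ its number of ramification points, and $b'\ge b$ its total ramification, so that $\chi(C)=n-b'$. Such covers are locally parametrized by their $b$ critical values. The unknowns are these values, the function $F$, and a function $w\in C^{2,\alpha}(C)$ with $\Re(w\,dz)|_{\dd C}=du^0$.

We impose the second equation in \eqref{eq:curve}, together with the $k-\chi(C)$ conditions that $\Re(w\,dz)$ has the periods prescribed by $u^0$ on a fixed basis of $H_1(C,\dd C)$. By Stokes' theorem, the form $\eta=\bar\dd w-\frac12F\,d\bar z$ always satisfies $\int\Re(\eta\wedge dz)=0$ on each component. We take this subspace of codimension $k$ as the target. The Riemann--Hilbert problem for $w$ has index $\chi(C)-2n$. For fixed $F$, the total real index is therefore
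$$\chi(C)-2n+2b-(k-\chi(C))+k=2(b-b').$$

We claim that the linearization in $(w,F)$ is surjective, and that it remains so if we also prescribe the variations of $w$, $\dd w$ and $u$ at finitely many interior points. Add to these points all ramification points and all points where $(z,w)$ is not injective. There are finitely many, since the discriminant has isolated zeros.

Given $\eta$, first solve the linearized equation near these points, with the prescribed values of $\dot w$ and $\dd\dot w$, and cut off. This reduces us to the case where $\eta$ vanishes near the points. By de Rham theory, there is a real $1$-form $\alpha$ with $d\alpha=\Re(\eta\wedge dz)$ which vanishes near the points and on $T\dd C$. Its integrals along loops, and along arcs joining the points and the boundary, can be prescribed on a homology basis. Define $\dot w$ by $\alpha=\Re(\dot w\,dz)$. The remaining error is a real function times $d\bar z$, supported where $(z,w)$ is an embedding. It can be approximated by variations of $F$. So the range is dense. It is also closed, by the Fredholm property, and the claim follows.

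Thus the solutions form a Banach manifold whose projection to $\cU$ has index $2(b-b')$. This settles the case $b<b'$. For $b=b'$, a balanced curve is smooth or nodal unless one of the following occurs:
\begin{enumerate}[(i)]
\item $\dd w=0$ at a ramification point;
\item a ramification point has the same image as another point;
\item two unramified branches are tangent, or three of them meet at a point;
\item there are two double points, at each of which the values of $u$ agree.
\end{enumerate}
Cases (i) and (ii) impose two real conditions. Case (iii) imposes four conditions, with two parameters for the position of the point. Case (iv) imposes six conditions, with four parameters. By the claim, each case is cut out transversely and has index $-2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:weave}, we may assume that the two fillings $L_0,L_1$ are spectral. Use the notation of Subsection \ref{ssec:equation}. By Lemma \ref{lem:generic} and the Sard--Smale theorem, for a generic small $G\in\mathcal B$ the segment
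$$F^\sigma=(1-\sigma)F_0+\sigma F_1+G,\qquad\sigma\in[0,1],$$
lies in $\cU\setminus\mathcal Z$. By Lemma \ref{lem:ift}, its endpoints lie in $\cU^{sm}$, and their fillings are Hamiltonian isotopic to $L_0$ and $L_1$.

Let $\mathcal V\subset\cU^{sm}$ be the set of functions whose filling is related to $L_0$ by Hamiltonian isotopies and by disk surgeries of the form \eqref{eq:neck}. The set of $\sigma$ with $F^\sigma\in\overline{\mathcal V}$ is closed and contains $0$. For such a $\sigma$, Lemma \ref{lem:compact} gives a balanced $F^\sigma$-curve, which is smooth or nodal. By Lemmas \ref{lem:ift} and \ref{lem:wall} and by (U), $F^\sigma$ has a neighborhood in which $\cU^{sm}$ is dense and any two fillings are related by at most one such surgery. This neighborhood meets $\mathcal V$, so it lies in $\overline{\mathcal V}$. Thus the set of these $\sigma$ is also open, and $F^1\in\overline{\mathcal V}$. By Lemma \ref{lem:ift}, $F^1\in\mathcal V$.\hfill$\Box$

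\subsection{Proof of Theorem \ref{thm:cluster}}
Connect $L$ to the filling of a Demazure weave, as in the previous proof. It suffices to consider two spectral fillings $L_+,L_-$ which are the resolutions \eqref{eq:neck} of a nodal curve. Let $T_+,T_-$ be their charts. We assume that $T_+$ is a cluster torus and that $T_-\ne T_+$, and we show that $T_-$ is an adjacent cluster torus.

After a small perturbation, no other sheet has the height of the node. Around the node, a family of filtrations determines four lines $l_1,\dots,l_4$ in a two-dimensional subquotient, with cyclically consecutive lines distinct. It extends over one resolution if $l_1\ne l_3$, and over the other if $l_2\ne l_4$. Up to sign, the cross-ratio of these lines is the monodromy $x_\pm$ along the vanishing cycle of $L_\pm$ \cite[Section 7]{CZ}. Hence $Z_\pm:=T_\pm\setminus T_\mp$ is contained in a level set of $x_\pm$.

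Every component of the normalization of the nodal curve has boundary. So some arc with ends on $\La_\beta$ crosses the vanishing cycle once, and the class of this cycle is primitive. Thus $x_\pm$ is a primitive monomial on $T_\pm$, up to a scalar, and its level sets are isomorphic to tori. Neither of $T_+,T_-$ contains the other, since their groups of units modulo constants have the same rank. The complement of an affine open set has pure codimension one. Therefore each $Z_\pm$ is a whole level set of $x_\pm$.

Let $A_j$ be the cluster variables of $T_+$. The mutable ones are pairwise non-associate primes \cite{GLS}. So exactly one of them, say $A_k$, vanishes on $Z_-$, and $T_-$ lies in
$$Y=\{A_j\ne0\text{ for all }j\ne k\}=\operatorname{Spec}\C[A_j^{\pm1}\,(j\ne k),A_k,A'_k]/(A_kA'_k-M).$$
Here $M$ is the exchange binomial, and the equality is a cluster localization \cite{Mu}. The irreducible divisor $\{A_k=0\}\subset Y$ is $\{M=0\}\times\mathbb A^1$. The complement of $T_-$ in $Y$ is the closure $\overline{Z_+}$, and hence
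$$Z_-=\big(\{M=0\}\times\mathbb A^1\big)\setminus\overline{Z_+}.$$
If the monomial $x_+$ involves $A_k$, then $\overline{Z_+}$ misses $\{A_k=0\}$. If it does not involve $A_k$ and $Z_+\ne T_+\cap\{M=0\}$, then $\overline{Z_+}$ misses the line over a generic point of $\{M=0\}$. In both cases the torus $Z_-$ would contain an affine line, which is impossible. So $\overline{Z_+}=\{A'_k=0\}$, and $T_-=Y\cap\{A'_k\ne0\}$ is the mutation of $T_+$ at $k$.\hfill$\Box$

\section{Two final remarks}

\subsection{Orientable fillings of knots}\label{ssec:orientable}
Suppose that $\La_\beta$ is a knot and a rainbow closure, so that it has a representative whose Reeb chords have degrees $0$ and $1$. Let $L$ be an orientable exact filling, with Maslov class $\mathfrak m\in H^1(L;2\Z)$. For a rigid disk with one positive puncture, the value of $\mathfrak m$ on its capped boundary is, up to sign, the degree of the chord. This value is even, so it is zero. Hence the local systems $\rho$ and $\rho\cdot\zeta^{\mathfrak m}$ induce the same augmentation for every $\zeta\in\C^*$. By \cite[Proposition 1.2]{GR}, distinct rank one local systems on an orientable filling of a knot induce distinct augmentations. So $\mathfrak m=0$ and $L$ is graded. For these knots, Theorems \ref{thm:main}--\ref{thm:weave} apply to all orientable exact fillings.

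\subsection{Newton polytopes}
Capovilla-Searle and Casals \cite{CC} ask which Newton polytopes arise from Lagrangian fillings. Theorem \ref{thm:cluster} reduces the sheaf-theoretic version of this question, for graded fillings of $\La_\beta$, to cluster theory. The restriction to $T_L$ of a regular function on $X(\beta)$, such as the coordinate of a crossing, is its Laurent expansion in some cluster. So every Newton polytope obtained from a graded filling is, up to a unimodular transformation, the Newton polytope of such an expansion. For rainbow closures, all of these expansions occur, by \cite{CG2}.

\end{document}
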